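\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\numberwithin{equation}{para}

\newcommand\chibar{\overline\chi}
\newcommand\ZZ{\mathbb Z}
\newcommand\wt{\widetilde}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Heegaard genus is linearly bounded by rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is a universal constant $C$ such that every closed, orientable $3$-manifold $M$ has Heegaard genus at most $C\rank\pi_1(M)$. When $M$ is hyperbolic, $\pi_1(M)$ may be replaced by any subgroup of finite index.

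Both statements follow from a theorem on actualizing subgroups. If $M$ is a simple $3$-manifold, every freely indecomposable $r$-generator subgroup of $\pi_1(M)$ is carried by a submanifold with incompressible boundary, Euler characteristic at least $1-r$, and Heegaard genus at most $Cr$.
\end{abstract}

\maketitle

\section{Introduction}

Theorem C of Guzman and Shalen \cite{GS} concerns a finitely generated, freely indecomposable subgroup $A$ of the fundamental group of a simple $3$-manifold $M$. Set $\eta=\dim H_1(A;\mathbb F_2)$. If $M$ has boundary, or has enough mod $2$ homology, the theorem provides a submanifold $Z$ with incompressible boundary that carries $A$, such that $\chi(Z)\ge1-\eta$ and $\dim H_1(Z;\mathbb F_2)$ is at most quadratic in $\eta$.

That theorem belongs to a program relating hyperbolic volume to topological complexity. As Shalen explains in \cite{Sh}, the measures of complexity that one would like to use are the rank of the fundamental group and the Heegaard genus $g(M)$. Homology stands in for them because of two gaps in our knowledge. One does not know how rank compares with genus, and one does not know how far either can drop in a finite cover. We close both gaps up to a universal factor. Our main result is an analogue of the theorem of \cite{GS} for rank and genus.

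\begin{TheoremA}
There is a constant $C$ with the following property. Let $M$ be a simple $3$-manifold, and let $A_0\le\pi_1(M)$ be a freely indecomposable subgroup with $r$ generators. Then $A_0$ is carried by a compact, connected three-dimensional submanifold $Z$ of $\inter M$ such that
\begin{itemize}
\item $\partial Z$ is incompressible in $M$ (and possibly empty);
\item $\chi(Z)\ge 1-r$; and
\item $Z$ is obtained from a handlebody of genus at most $Cr$ by attaching $2$-handles and $3$-handles.
\end{itemize}
\end{TheoremA}

If $M$ is closed and $A_0$ has finite index, then $Z$ must be all of $M$. This leads to the next two results. All three are proved in Section \ref{main section}.

\begin{TheoremB}
There is a constant $C$ such that, if $M$ is an orientable hyperbolic $3$-manifold of finite volume and $\pi_1(M)$ has a finite-index subgroup with $r$ generators, then $g(M)\le Cr$.
\end{TheoremB}

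\begin{TheoremC}
There is a constant $C$ such that every closed, connected, orientable $3$-manifold $M$ satisfies
$$\rank\pi_1(M)\le g(M)\le C\rank\pi_1(M).$$
\end{TheoremC}

Waldhausen asked whether rank and genus are always equal. Boileau and Zieschang \cite{BZ} found Seifert fibered counterexamples. The difference can be arbitrarily large for graph manifolds, by Schultens and Weidmann \cite{SW}, and for hyperbolic manifolds, by Li \cite{Li}. These examples left open whether the ratio is bounded. In the positive direction, Biringer and Souto \cite{BS} bound the genus of a closed hyperbolic manifold in terms of its rank and its injectivity radius. Zevenbergen \cite{Ze} shows that genus equals rank for all but finitely many closed arithmetic manifolds of each rank. Theorem C gives the correct order of growth for all closed orientable manifolds. We make no attempt to estimate $C$.

Shalen \cite[Conjectures 4.2 and 4.3]{Sh} conjectured that neither the rank nor the genus of a hyperbolic $3$-manifold drops by more than $1$ in a finite cover. By Theorem B, neither drops by more than a universal factor, whatever the degree. The theorem also shows that a tower of covers has positive rank gradient if and only if it has positive Heegaard gradient. By Lackenby's work \cite{La} this includes all towers with property $(\tau)$. See Ab\'ert and Nikolov \cite{AN} for the connection with fixed price.

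Here is a sketch of the proof of Theorem A. We build $Z$ in stages, starting from the empty set. At each stage $A_0$ lies in the group generated by the fundamental groups of the components of $Z$ and by some further elements. If this group is their free product, then $Z$ carries $A_0$. If not, a folding argument isolates a minimal relation, which involves $k$ of the factors and takes place in the complement of $Z$. Our central technical result, Theorem \ref{first relation}, enlarges $Z$ so as to absorb these $k$ factors. The number of new $1$-handles is linear in $k$ and in the decrease of $-\chi(Z)$. It does not depend on the genus of $\partial Z$, and this is why the total over all stages is linear in $r$.

To prove Theorem \ref{first relation} we choose a submanifold $Y$ which is \emph{critical}: the relation holds in $Y$, but fails once anything essential is drilled out of $Y$. We give $Y$ a negatively curved metric whose new boundary is almost totally geodesic, and we grow a region $U$ in $Y$ by shortening a loop that represents the relation. After each step we replace $U$ by the image of a compression body bounded by a least area surface. Criticality allows the process to continue as long as an area functional stays below the area of the new boundary. The process has to stop before the loop shrinks to a point. When it stops, the Gauss--Bonnet bound for the least area surface is sharp up to an error of the order we want. Outside a set of that size, the surface therefore lies close to the new boundary and $U$ fills $Y$. The part of $Y$ that is filled compresses away completely, and the handles of $Y$ come from the remainder.

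Several ingredients are borrowed. The least area surfaces are a version of the shrinkwrapping of Calegari--Gabai \cite{CG} and Soma \cite{So}. Our barriers are $\mu$-bubbles in the sense of Gromov \cite{Gr}, and the final count of handles follows J\o rgensen and Thurston. The algebra uses the folds of Stallings and Bestvina--Feighn \cite{BF}, ideas from Weidmann's work on accessibility \cite{W1}, and trees of cylinders \cite{GL}. The theorem of \cite{GS} is used to show that critical submanifolds exist.

Section \ref{prelim} contains background. Section \ref{annuli} controls essential annuli, and Section \ref{folding} contains the folding argument. Theorem \ref{first relation} is proved in Sections \ref{critical section}--\ref{counting}.

\section{Preliminaries}\label{prelim}

\begin{para}
All $3$-manifolds are orientable, and groups act on trees without inversions. We write $\chibar=-\chi$, and $\Fr$ for the frontier. The letter $C$ denotes universal constants, which may change from line to line.

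We follow the terminology of \cite{GS}. A closed surface in a $3$-manifold is \emph{incompressible} if it is $\pi_1$-injective and has no sphere component. A compact, connected $3$-manifold is \emph{simple} if it is irreducible and boundary-irreducible and its fundamental group is infinite and contains no $\ZZ^2$. By geometrization this group is a torsion-free, convex cocompact Kleinian group. In particular, the commensurator of an infinite cyclic subgroup is cyclic. A subgroup is \emph{carried} by a connected subspace if it is conjugate into the image of the fundamental group of that subspace. A non-trivial group is \emph{freely indecomposable} if it is neither $\ZZ$ nor a non-trivial free product. Equivalently, it fixes a vertex in every action on a tree with trivial edge stabilizers.

We use the classical theory of Haken manifolds \cite{Ja} and of the characteristic submanifold \cite{JS} freely.
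\end{para}

\begin{para}\label{handles}
Let $Y$ be a compact $3$-manifold, and let $\partial Y$ be the disjoint union of closed surfaces $F$ and $F'$, possibly empty. We denote by $h(Y,F)$ the least number of $1$-handles in a handle decomposition of $Y$ built on a collar of $F$, and we set $h(Y)=h(Y,\emptyset)$. For a closed, connected manifold, $h$ is the Heegaard genus.

The number $h(Y,F)$ does not increase if we attach a $2$-handle or a $3$-handle along $F'$, or discard a component. Nor does it increase if we cut $Y$ along a disk with boundary in $F'$. This follows from the strong form of Haken's lemma \cite[Theorem 1.3]{Sc}, by which a Heegaard surface can be isotoped to meet a given disk in at most one circle.

Set $\Delta(Y,F)=\chibar(Y)-\chibar(F)=\frac12(\chibar(F')-\chibar(F))$. If $Y$ is connected, then
\begin{equation}\label{flip}
h(Y,F)\le h(Y,F')+\Delta(Y,F)+1.
\end{equation}
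To see this, take a decomposition built on $F'$, with $n_i$ handles of index $i$, such that $n_1=h(Y,F')$ and $n_3\le1$. Then $n_0-n_1+n_2-n_3=\Delta(Y,F)$, and the dual decomposition has $n_2$ handles of index $1$.
\end{para}

\begin{para}\label{lifts}
Let $X$ be a compact $3$-manifold whose components are irreducible and aspherical, and let $F$ be a union of incompressible components of $\partial X$. Let $K\supset F$ be a finite $2$-complex, and let $\phi:K\to X$ be a map which is the identity on $F$. A \emph{domain} is a compact three-dimensional submanifold $Y\subset X$ with $Y\cap\partial X=F$. A \emph{lift} of $\phi$ to $Y$ is a map $\psi:K\to Y$ which is homotopic to $\phi$ in $X$ rel $F$. We say that $\psi$ is \emph{engaged} if $\pi_1(K_0)/N$ is freely indecomposable for every component $K_0$ of $K$ and every normal subgroup $N$ with $\ker\psi_*\le N\le\ker\phi_*$. An engaged lift remains engaged when $Y$ is enlarged.

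We shall use the following criterion. Suppose that $K$ is connected, and that $Y_1\subset Y$ is a domain which is $\pi_1$-injective in $Y$. Consider the map $\wt K\to\wt Y$ of universal covers induced by $\psi$. Suppose that some component of the preimage of $Y_1$ is invariant under $\pi_1(K)$, and contains the image of the preimage of $F$ in $\wt K$. Then $\phi$ has a lift to $Y_1$ with the same kernel as $\psi$. Indeed, that component is simply connected, so the given map on the preimage of $F$ extends equivariantly over the $2$-complex $\wt K$. The result is a lift because $X$ is aspherical.
\end{para}

The next lemma is a variant of \cite[Lemma 2.15]{GS}.

\begin{lemma}\label{compress}
Let $Y$ be a domain with no sphere in its boundary which admits an engaged lift. Then there is a domain $Y^*$, with frontier incompressible in $X$, which admits an engaged lift meeting each of its components, and which satisfies
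$$h(Y^*,F)\le h(Y,F),\qquad \chibar(Y^*)\le\chibar(Y).$$
The second inequality is strict if $Y$ is connected and $\Fr Y$ is compressible in $X$ and has no torus component.
\end{lemma}

\begin{proof}
Discard the components missed by the lift. Suppose that the frontier has a compressing disk. If the disk lies outside $Y$, attach it as a $2$-handle. If it lies inside $Y$, cut along it. In the second case the image of each $\pi_1(K_0)$ fixes a vertex of the tree dual to the disk. No non-trivial element fixes two vertices, so this vertex contains the relevant lifts of $F$. By \ref{lifts} we still have an engaged lift. Again discard the components that it misses. If a sphere has appeared, it bounds a ball in $X$ containing no remaining component, and we attach that ball.

By \ref{handles} these moves do not increase $h$. They lower $\chibar$ unless the compressed component was a torus, in which case they preserve it. The process ends, because the sum of the squares of the genera of the frontier components decreases.
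\end{proof}

\begin{lemma}\label{access}
Let $B$ be the fundamental group of a finite bipartite graph of groups $\mathcal G$ with black and white vertices. Suppose that
\begin{itemize}
\item the edge groups and the black vertex groups are infinite cyclic;
\item the group of each black leaf properly contains its edge group; and
\item each white group is the fundamental group of a finite $2$-complex with $\chibar\ge1$.
\end{itemize}
Let $\mathcal G_0$ be a subgraph with at most $n$ components. Suppose that $B$ is generated by $n$ subgroups, each of which is cyclic or is conjugate into the group of a component of $\mathcal G_0$. Then at most $9n$ edges lie outside $\mathcal G_0$.
\end{lemma}

\begin{proof}
Let $e$, $w$, $b$ and $\ell$ be the numbers of edges, white vertices, black vertices and black leaves outside $\mathcal G_0$. Let $(\mathcal X,\mathcal X_0)$ be the associated pair of $2$-complexes. The first Betti numbers of the pairs $(\mathcal X,\mathcal X_0)$ and $(\mathcal G,\mathcal G_0)$ are at most $2n$. Taking Euler characteristics gives $w\le2n$ and $e-w-b\le2n$. Killing the stable letters and all vertex groups except those of the $\ell$ leaves maps $B$ onto a free product of $\ell$ non-trivial groups, so $\ell\le n$ by Grushko's theorem. If $e>0$ then $e\ge2b-\ell$, and hence $e\le4n+(e+n)/2$.
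\end{proof}

The condition on white groups holds for every finitely generated, non-cyclic subgroup of the fundamental group of a simple manifold with boundary. By Scott's core theorem, such a subgroup is the fundamental group of a compact irreducible manifold whose boundary is non-empty and contains no sphere or torus.

\section{Essential annuli}\label{annuli}

\begin{para}
In this section $M$ is a simple $3$-manifold and $\Gamma=\pi_1(M)$. A compact three-dimensional submanifold $Z\subset\inter M$, possibly empty or disconnected, is \emph{admissible} if $\partial Z$ is incompressible in $M$. The components of $Z$ and of $X=\overline{M-Z}$ are then simple. Let $T_Z$ be the tree dual to the preimage of $\partial Z$ in the universal cover of $M$. Its vertices are the components of the preimages of $Z$ and $X$, which we call \emph{$Z$-vertices} and \emph{$X$-vertices}. We write $\Gamma_z$ for the stabilizer of a vertex $z$.

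A \emph{binding} of $Z$ is a solid torus in $Z$ whose frontier is a non-empty union of essential annuli. Two bindings are \emph{commensurable} if non-zero powers of their cores are freely homotopic in $Z$. Let $\alpha(Z)$ be the largest number of disjoint, pairwise incommensurable bindings of $Z$. The next lemma, applied to $\emptyset\subset Z$, shows that this number is finite.
\end{para}

\begin{lemma}\label{alpha}
Let $Z\subset Z'$ be admissible, and suppose that $Z'$ is obtained from $Z$ by attaching handles, $n$ of which have index $1$. Then $\alpha(Z')\le\alpha(Z)+18n$.
\end{lemma}

\begin{proof}
We may assume that $Z'$ is connected. If $n=0$ then $Z'$ is isotopic to $Z$, so assume that $n\ge1$. Then $Z$ has at most $n+1$ components, and $\pi_1(Z')$ is generated by $n+1$ subgroups, each cyclic or carried by a component of $Z$.

Take a family of disjoint, pairwise incommensurable bindings of $Z'$. A complementary solid torus is adjacent to only one of them, and their union is again a binding. So we may assume that no complementary piece is a solid torus. The dual graph of groups $\mathcal G$ is then as in Lemma \ref{access}. Isotope $Z$ so that $\partial Z$ meets the frontier annuli in as few curves as possible. Then $Z$ meets these annuli in annuli that are essential in $Z$. Hence each binding that meets $Z$ contains a binding of $Z$, and there are at most $\alpha(Z)$ of these. Apply Lemma \ref{access} to the subgraph met by $Z$. It shows that there are at most $9(n+1)\le18n$ other bindings.
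\end{proof}

\begin{para}\label{psi}
Let $b\ge38$ be a constant, to be fixed in Section \ref{main section}, and set
$$\Psi(Z)=h(Z)+2\alpha(Z)+b\,\chibar(Z).$$
All three terms are non-negative. In the situation of Lemma \ref{alpha} we have
\begin{equation}\label{growth}
\Psi(Z')\le\Psi(Z)+37n+b\,(\chibar(Z')-\chibar(Z)).
\end{equation}
For admissible submanifolds we write $Z\preceq Z'$ if $Z\subset Z'$ and $\chibar(Z')\le\chibar(Z)$. We say that $Z$ is \emph{reduced} if $\Psi(Z)\le\Psi(Z')$ whenever $Z\preceq Z'$.
\end{para}

\begin{lemma}\label{reduced}
Let $Z$ be reduced.
\begin{enumerate}
\item Every component of the characteristic submanifold of the pair $(X,\partial Z)$ is a solid torus. A subgroup of $\Gamma$ that fixes two edges of $T_Z$ at an $X$-vertex is cyclic.
\item No non-trivial element of $\Gamma$ fixes a path of length $14$ in $T_Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
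Any other component is an $I$-bundle over a surface of negative Euler characteristic, with horizontal boundary in $\partial Z$. Attaching it to $Z$ uses one $1$-handle and lowers $\chibar$. We make the result admissible by Lemma \ref{compress}, applied in $X$ with $K=F=\partial Z$. By \eqref{growth}, $\Psi$ has decreased, a contradiction.

Call the cores of the annuli in which these solid tori meet $\partial Z$ \emph{sutures}. Suppose that $c\ne1$ fixes two edges at an $X$-vertex. By the enclosing property, $c$ preserves a lift of one of the solid tori, and this lift meets each of the two corresponding planes in a $c$-invariant strip about a lift of a suture. There are only finitely many sutures, whereas a non-cyclic subgroup of a surface group represents infinitely many primitive closed geodesics. This proves (1).

Now suppose that $c\ne1$ fixes a path of length $14$. The commensurator $D$ of $\langle c\rangle$ is cyclic, so it fixes a vertex. Along the path, the distance to that vertex first decreases and then increases. Hence the interior of the path contains consecutive vertices $x_1,z_1,x_2,z_2,x_3$ in distinct $D$-orbits, where the $x_i$ are $X$-vertices. The four edges between them give sutures $s_1,\dots,s_4$. These are pairwise non-isotopic, and hence disjoint, since an isotopy would give an element of $D$ carrying one edge to another. For the same reason no powers of $s_2$ and $s_3$ are homotopic in $Z$. The annulus theorem gives essential annuli $A_1,A_2\subset Z$ bounded by $s_1\cup s_2$ and $s_3\cup s_4$. Their cores are incommensurable in $Z$, so we can make them disjoint. There is also an annulus $E\subset X$ bounded by $s_2\cup s_3$.

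Let $Z'$ be the union of $Z$ with a regular neighborhood of $E$. This uses one $1$-handle and preserves $\chibar$, and $\partial Z'$ contains no sphere or torus. If $\partial Z'$ is compressible, then compressing lowers $\chibar$, and we get a contradiction as before. So $Z'$ is admissible.

A regular neighborhood $B$ of $A_1\cup E\cup A_2$ is a binding of $Z'$ with four frontier annuli. It is therefore not vertical in an $I$-bundle, and so it lies in a solid torus component of the characteristic submanifold of $Z'$ (see \cite[Lemmas 3.14 and 3.16]{GS}). Take a family of bindings realizing $\alpha(Z')$, isotope it into the characteristic submanifold, and delete the member commensurable with $B$ if there is one. The remaining members are disjoint from $B$. They are bindings of $Z$, because a parallelism in $Z$ from one of their annuli to $\partial Z$ could not contain an essential annulus $A_i$, and so would be a parallelism in $Z'$. Together with neighborhoods of $A_1$ and $A_2$ they show that $\alpha(Z)\ge\alpha(Z')+1$. Thus $\Psi(Z')\le\Psi(Z)+1-2$, a contradiction.
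\end{proof}

\begin{lemma}\label{join}
Let $Z$ be admissible, and let $z,z'$ be $Z$-vertices with $\Gamma_z\cap\Gamma_{z'}\ne1$. Then there is an admissible $Z'\succeq Z$, with $\Psi(Z')\le\Psi(Z)+700$, such that $z$ and $z'$ are contained in a single $Z'$-vertex.
\end{lemma}

\begin{proof}
After enlarging $Z$ without increasing $\Psi$ or $\chibar$, we may assume that it is reduced. The path from $z$ to $z'$ then has at most six $X$-vertices. Each gives a map of an annulus into a solid torus of the characteristic submanifold of $(X,\partial Z)$. Let $K$ be the union of $\partial Z$ with these annuli. Let $Y$ be the union of a collar of $\partial Z$ with these solid tori, joined to the collar only along the sutures that are used, of which there are at most twelve. Then $h(Y,\partial Z)\le18$ and $\chibar(Z\cup Y)=\chibar(Z)$. The map $K\to Y$ is engaged, because the surface groups and the annulus groups of $K$ inject into $\Gamma$. Now apply Lemma \ref{compress} and \eqref{growth}.
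\end{proof}

\section{Folding}\label{folding}

\begin{para}
Let $A=P_1*\dots*P_m*\Phi$ be finitely generated, where the $P_i$ are non-trivial and $\Phi$ is free. The conjugates of the $P_i$ are the \emph{peripheral subgroups}. An element or subgroup is \emph{peripheral} if it is trivial or lies in one of them. The \emph{Kurosh rank} of $A$ is $m+\rank\Phi$. By Kurosh's theorem, subgroups of $A$ inherit such a structure.

A \emph{Grushko tree} is an $A$-tree with trivial edge stabilizers whose non-trivial vertex stabilizers are the conjugates of the $P_i$. The Kurosh rank equals the first Betti number of the quotient graph plus the number of its vertices with non-trivial group. A \emph{free factor} is a vertex stabilizer in an $A$-tree with trivial edge stabilizers in which each $P_i$ fixes a vertex. A free factor has a complementary one, and their Kurosh ranks add up to that of $A$.

Let $R$ be an $A$-tree with peripheral edge stabilizers in which each $P_i$ fixes a vertex. For a conjugate $P$ of some $P_i$, let $R_P$ be the union of the fixed sets of the non-trivial elements of $P$. This is a subtree, and every edge with non-trivial stabilizer lies in exactly one $R_P$.
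\end{para}

\begin{lemma}\label{fold}
Let $A$ act on a tree $T$ with at least one edge. Suppose that each $P_i$ fixes a vertex $z_i$, and that some non-peripheral element acts trivially. Then there are an $A$-tree $R$ and an equivariant map $R\to T$, taking edges to edges, such that
\begin{enumerate}
\item the edge stabilizers of $R$ are peripheral, and $P_i$ fixes a vertex mapping to $z_i$;
\item each $R_P$ maps injectively to $T$; and
\item for some vertex $v$ of $R$, the stabilizer $A_v$ contains a non-peripheral element that fixes an edge of $T$ at the image of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Map a Grushko tree to $T$, sending the vertex of $P_i$ to $z_i$. Subdivide it, and collapse the edges that map to points. The result satisfies (1). Let $a$ be a non-peripheral element acting trivially on $T$, and let $y$ be a vertex. If (3) fails then $ay\ne y$. The path from $y$ to $ay$ maps to a closed path, so it contains two consecutive edges with the same image. Fold them equivariantly. The stabilizer of the new edge fixes the common vertex of the two edges, and it fixes their image in $T$. Since (3) fails, all its elements are peripheral, and so it is peripheral. Thus (1) persists, and the distance from $y$ to $ay$ has decreased. After finitely many folds, (3) holds.

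Now perform all possible folds of pairs of edges lying in a common $R_P$, and pass to the direct limit. The stabilizer of an edge produced in this way normalizes $P$, so it lies in $P$. We obtain (2) and keep (1) and (3).
\end{proof}

\begin{lemma}\label{factor}
Let $R$ satisfy (1) of Lemma \ref{fold}. Then each vertex stabilizer $A_v$ has finite Kurosh rank. Let $A'=E_1*\dots*E_s*\Phi'$ be a free factor of $A_v$, and let $P^{(i)}$ be the peripheral subgroup of $A$ containing $E_i$. Then $A$ has a free factor $A^+$, of the same Kurosh rank as $A'$, generated by
\begin{itemize}
\item the group $A'$;
\item one $P^{(i)}$ from each conjugacy class occurring among $P^{(1)},\dots,P^{(s)}$; and
\item for each remaining index $j$, an element conjugating one of the chosen groups to $P^{(j)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Replace each $R_P$ by the cone on its vertex set. The $R_P$ share no edges, so the result is a tree. The cone point has stabilizer $P$, the cone edge ending at a vertex $u$ has stabilizer $A_u\cap P$, and the other edges have trivial stabilizer. Replace each old vertex $u$ by a Grushko tree for $A_u$, attach each cone edge at the vertex that its stabilizer fixes, and collapse the cone edges. This gives a Grushko tree for $A$. The quotient graph for $A_v$ maps to the quotient graph for $A$, and the only identifications are among vertices with non-trivial group. Such identifications do not change the Kurosh rank. Choose the tree for $A_v$ so that $A'$ is the group of a connected subgraph, and let $A^+$ be the group of its image.
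\end{proof}

\section{Critical submanifolds}\label{critical section}

Let $X$ be a simple $3$-manifold and let $\partial_0X$ be a union of components of $\partial X$. We call an element of $\pi_1(X)$ a \emph{boundary element} if it is trivial or is conjugate into the fundamental group of a component of $\partial_0X$.

\begin{theorem}\label{first relation}
There is a constant $C_0$ with the following property. Let $A=P_1*\dots*P_s*\Phi$ have Kurosh rank $k\ge2$, and let $\rho:A\to\pi_1(X)$ be a homomorphism. Suppose that:
\begin{enumerate}
\item each $P_i$ either is infinite cyclic and contains an element whose image is a non-trivial boundary element, or maps isomorphically onto a conjugate of $\pi_1(F_i)$ for a component $F_i$ of $\partial_0X$, the $F_i$ being distinct; and
\item some non-peripheral element of $A$ maps to a boundary element, but no such element lies in a proper free factor of $A$.
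\end{enumerate}
Then $\rho(A)$ is carried by a compact, connected submanifold $Y^*\subset X$ with incompressible frontier, such that $F=Y^*\cap\partial X$ is a union of components of $\partial_0X$ and
$$\Delta(Y^*,F)\le k-1,\qquad h(Y^*,F)\le C_0\,\bigl(2k-\Delta(Y^*,F)\bigr).$$
\end{theorem}

We keep these hypotheses until the end of Section \ref{counting}.

\begin{para}\label{complex}
If $\rho$ is not injective (\emph{Case 1}), choose $w\ne1$ in its kernel. If $\rho$ is injective (\emph{Case 2}), choose a non-peripheral $w$ that maps to a boundary element. In both cases $w$ is non-peripheral and lies in no proper free factor. Let $\mathcal E$ consist of one element of each cyclic $P_i$ as in (1), together with $w$ in Case 2. For each $e\in\mathcal E$ choose a loop $c_e$ in $\partial_0X$ representing the conjugacy class of $\rho(e)$. Let $F$ be the union of the $F_i$ and the components that contain the $c_e$.

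Let $K_A$ be a complex with fundamental group $A$, formed from the $F_i$ and a graph that contains a circle for each cyclic $P_i$. Form $K$ from $K_A\cup F$ by attaching, for each $e\in\mathcal E$, an annulus from a loop representing $e$ to $c_e$. Then $K$ is connected, and $\rho$ extends to a map $\phi:K\to X$ which is the identity on $F$. The group $\pi_1(K)$ is generated by at most $4k$ subgroups, each cyclic or conjugate to the group of a component of $F$. We now use the language of \ref{lifts}.
\end{para}

\begin{lemma}\label{engaged}
In Case 2 every lift of $\phi$ is engaged. In Case 1 every lift that is not injective on $A$ is engaged.
\end{lemma}

\begin{proof}
Let $B=\pi_1(K)/N$ be as in \ref{lifts}. It is non-trivial, since $\rho$ is injective on proper free factors. Let $B$ act on a tree $T$ that has an edge, with trivial edge stabilizers. The groups of the components of $F$ inject into $B$, so each fixes a vertex. Hence so does each $e\in\mathcal E$, and so does each $P_i$.

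We claim that $A$ fixes a vertex. In Case 2 the group $A$ acts with trivial edge stabilizers, and $w$ lies in a vertex stabilizer, which must therefore be $A$. In Case 1 apply Lemma \ref{fold}. Peripheral subgroups inject into $B$, so $R$ has trivial edge stabilizers. Thus $A_v$ is a free factor containing a non-trivial element of $N$, and $A_v=A$ by hypothesis (2).

A non-trivial element of $B$ fixes at most one vertex, and the cores of the annuli are non-trivial in $B$. So all of $B$ fixes the vertex fixed by $A$.
\end{proof}

\begin{para}\label{minimal}
Let $Y$ be a simple domain and let $\psi$ be an engaged lift to $Y$. We say that $(Y,\psi)$ is \emph{minimal} if every connected domain in $Y$ to which $\psi$ lifts, and whose frontier is incompressible in $Y$, is the complement of a collar of $\Fr Y$.

Call a connected domain \emph{atoroidal} if it is irreducible and its fundamental group contains no $\ZZ^2$. An engaged lift to an atoroidal domain $Q$ can be homotoped in $Q$ to give a minimal pair. Indeed, Lemma \ref{compress}, with $Q$ as the ambient manifold, gives a simple domain which is $\pi_1$-injective in $Q$. If the resulting pair is not minimal we pass to a smaller domain, and this stops by Haken's finiteness theorem. In particular, by Lemma \ref{engaged}, minimal pairs exist.

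The numbers $\chibar(Y)$ for minimal pairs are bounded. To see this we may assume that $\partial Y\ne\emptyset$. We may also ignore $I$-bundles with $F\neq\emptyset$, for which $\chibar(Y)\le\chibar(F)$. By \cite[Theorem C]{GS}, the group $\psi_*\pi_1(K)$ is carried by a submanifold $Y_1\subset\inter Y$ with incompressible boundary and $\chibar(Y_1)<\rank\pi_1(K)$. Let $\wt Y_1$ be an invariant lift of $Y_1$. Each lift of a component of $F$ that comes from $\wt K$ has a stabilizer preserving $\wt Y_1$. By Waldhausen's theorem it is therefore joined to $\wt Y_1$ by the lift of a product region of $Y$. Adding these products to $Y_1$ gives a domain homeomorphic to $Y_1$, to which $\psi$ lifts by \ref{lifts}. Minimality gives $\chibar(Y)=\chibar(Y_1)$.

We fix a minimal pair $(Y,\psi)$ with $\chibar(Y)$ as large as possible, and call it \emph{critical}. Set $F'=\Fr Y$ and $\Delta=\Delta(Y,F)$. By Lemma \ref{compress}, Theorem \ref{first relation} will follow once we prove
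\begin{equation}\label{goal}
\Delta\le k-1,\qquad h(Y,F)\le C_0(2k-\Delta).
\end{equation}
From now on domains lie in $Y$, and lifts are lifts of $\psi$. We call such a lift engaged if it is engaged as a lift of $\phi$.
\end{para}

\begin{lemma}\label{critical}
If an atoroidal domain $Q\subset Y$ admits an engaged lift, then $Y-Q$ lies in a collar of $F'$.
\end{lemma}

\begin{proof}
Homotope the lift to obtain a minimal pair with domain $Y'\subset Q$. Then $\chibar(Y')\le\chibar(Y)$. If $\Fr Y'$ were compressible in $Y$, Lemma \ref{compress} would lift $\psi$ to a connected domain with incompressible frontier and $\chibar<\chibar(Y)$, contrary to the minimality of $(Y,\psi)$. So $\Fr Y'$ is incompressible in $Y$, and by minimality $Y-Y'$ is a collar.
\end{proof}

\begin{para}\label{pieces}
The characteristic submanifold of the pair $(Y,F')$ gives a system $\mathcal A$ of disjoint essential annuli with boundary in $F'$. It cuts $Y$ into bindings and other \emph{pieces}, with each annulus lying between a binding and a piece. (Compare the a-b splitting of \cite{GS}.) A piece $G$ is of one of two kinds.

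A \emph{page} is an $I$-bundle with horizontal boundary $G\cap F'$, over a surface of negative Euler characteristic. We model it by a totally geodesic surface of finite area in a complete hyperbolic $3$-manifold that retracts onto that surface.

For every other piece, the double along $G\cap F'$ is hyperbolizable. Choose a geometrically finite structure on the double which is symmetric and has no rank-one cusps \cite{Mo}. This gives $G$ a hyperbolic metric with totally geodesic boundary $G\cap F'$, a cusp for each annulus of $\mathcal A$ in $G$, and a convex cocompact end for each component of $F$ in $G$. (If $F'=\emptyset$, then $G=Y$ and no doubling is needed.)

In both cases, distinct conjugates of annulus groups in $\pi_1(G)$ are incommensurable.
\end{para}

\begin{lemma}\label{few annuli}
The system $\mathcal A$ has at most $36k$ annuli.
\end{lemma}

\begin{proof}
The group $B=\psi_*\pi_1(K)$ acts on the tree dual to $\mathcal A$. Let $T'$ be its minimal invariant subtree. A non-cyclic group fixes no edge, so $T'$ contains the vertices fixed by the surface groups coming from $F\subset K$. Edge stabilizers in $T'$ are non-trivial, since $B$ is freely indecomposable. Hence the stabilizers of the vertices of $T'$ that correspond to pieces are not cyclic. Apply Lemma \ref{access}, with $\mathcal G_0$ the set of vertices corresponding to the components of $F$. It shows that $T'/B$ has at most $36k$ edges.

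Suppose that some annulus of $\mathcal A$ is not the image of one of these edges. By \ref{lifts}, $\psi$ then has an engaged lift to a component of the exterior of that annulus, and this component is atoroidal. By Lemma \ref{critical} the annulus lies in a collar of $F'$, which is absurd.
\end{proof}

\begin{para}\label{metric}
We now assemble the pieces into a metric on $Y$. Fix a small $\delta>0$. Replace each piece by its $\delta$-neighborhood in the complete manifold obtained by adding Fuchsian ends. In the upper half-space model, each cusp then has the form
$$\{-z\sinh\delta\le y\le d+z\sinh\delta\}\big/(x\mapsto x+1)$$
for large $z$, where $d\ge0$. Fix a large $z_0$. For each binding, place the adjacent cusps side by side, periodically in $y$ and in their cyclic order around the binding. Space them so that, in the $(y,z)$-plane, the two rays bounding each gap are tangent at height $z_0$ to a geodesic semicircle. Above height $z_0$, take the whole region lying over these semicircles, and smooth the profile curve slightly while keeping it convex. The boundary is convex and has positive mean curvature.

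The quotient of this region by translations $(1,0)$ and $(x_0,L)$, where $L$ is the period, is the binding with its core removed. Adding an integer to $x_0$ changes this identification by a twist along an annulus. So we may arrange that the meridian is longer than $2\pi$ on a horospherical torus above the semicircles. The Gromov--Thurston theorem \cite{BlH} then lets us restore the core with negative curvature. Finally, truncate the convex cocompact ends along distant, smooth, strictly convex surfaces.

We obtain a negatively curved metric on $Y$ whose boundary is convex and has positive mean curvature. Let $W$ be the union of the bindings, cut off at height $z_0$, and set $V=\overline{Y-W}$. The curvature is $-1$ on $V$. Let $V_0\subset V$ be the part lying in the unthickened pieces other than pages, and let $\Sigma$ be their totally geodesic boundary. Set
$$a=2\pi\chibar(F').$$
We take $\delta$ so small and $z_0$ so large that
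\begin{equation}\label{errors}
|\area(F'\cap V)-a|,\qquad \area(\partial W),\qquad \vol(V-V_0)
\end{equation}
are all less than $1/10$.

Fix a small universal $\epsilon_0>0$ such that, in every hyperbolic $3$-manifold, the $20$-neighborhoods of the components of the $\epsilon_0$-thin part are disjoint embedded tubes and cusps. Let $\Theta$ be the intersection of $V_0$ with the $1$-neighborhood of the thin part of the doubled pieces. We may assume that $V_0\cap W$ lies deep inside $\Theta$, and that $F$ is far from $\Sigma\cup\Theta$. Define a continuous function $f$ on $Y$ by
$$f=\min\bigl(1,\dist(\,\cdot\,,\Sigma\cup\Theta)\bigr)\ \text{ on }V_0,\qquad f=0\ \text{ elsewhere.}$$
A \emph{region} is a compact subset $Q$ of $Y$, of finite perimeter, containing a neighborhood of $F$. Its perimeter $\Per(Q)$ counts boundary in $F'$ but not in $F$. We set
$$J(Q)=\Per(Q)-\int_{Y-Q}f.$$
\end{para}

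\begin{lemma}\label{calibration}
If $Q$ is a smooth domain and $Y-Q$ lies in a collar of $F'$, then $J(Q)\ge a-1$.
\end{lemma}

\begin{proof}
Let $\wt F$ be a component of the preimage of $F'$ in the universal cover, and let $\wt V$ be a component of the preimage of $V$. By a \emph{side} of $\wt V$ we mean a component of its intersection with the preimage of $F'$. At most one side lies in $\wt F$. Otherwise a path in $\wt F$ between two sides would leave $\wt V$ through one boundary line of a lifted annulus and return through the other, and the annulus would be inessential.

Define a unit vector field $\xi$ on $\wt V$ as follows. If a side lies in $\wt F$, let $d$ be the signed distance from the corresponding geodesic plane, equal to $-\delta$ on that side, and set $\xi=\nabla d$. Then $\operatorname{div}\xi=2\tanh d$. If no side lies in $\wt F$, exactly one cusp of $\wt V$ leads toward $\wt F$. Let $\xi$ be the unit normal to its horospheres, pointing away from the cusp. Then $\operatorname{div}\xi=2$. In both cases $\operatorname{div}\xi\ge f$ over $V_0$, and $\operatorname{div}\xi\ge-2$ everywhere.

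The field $\xi$ is invariant under the stabilizer of $\wt F$, so it descends to the part of $V$ in the corresponding component of the collar. Apply the divergence theorem to $V-Q$. It gives
$$\int_{Y-Q}f-2\vol(V-V_0)\le\Per(Q)+\area(\partial W)-\area(F'\cap V),$$
and the lemma follows from \eqref{errors}.
\end{proof}

\section{Barriers and wrappings}\label{wrapping section}

Mean curvature $H$ is the sum of the principal curvatures, and is positive for the boundary of a strictly convex set. Interiors are taken relative to $Y$. A \emph{barrier} is a smooth domain $Q^+$ such that
\begin{enumerate}[({B}1)]
\item $J(Q^+)<a-1$;
\item $H>-f$ on $\partial Q^+$; and
\item $J(Q')\ge J(Q^+)$ for every region $Q'\supset Q^+$.
\end{enumerate}

\begin{lemma}\label{barrier}
If $Q_0$ is a region with $J(Q_0)<a-1$, then every compact subset $E$ of $(\inter Q_0)-F'$ lies in a barrier.
\end{lemma}

\begin{proof}
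We may assume that $E$ contains a collar of $F$. Choose a smooth function $f_0$ with $f-\epsilon<f_0<f$. Choose a smooth function $\beta\ge0$, supported in $(\inter Q_0)-F'$ and equal to $1$ near $E$. Set $f_1=f_0-\Lambda\beta$, and let $Q^+$ minimize
$$J_1(Q)=\Per(Q)-\int_{Y-Q}f_1$$
among sets of finite perimeter containing the collar.

If $\Lambda$ is large then $Q^+$ contains a neighborhood of $E$. Indeed, by the divergence theorem, adding a small ball $B$ of fixed radius raises the perimeter by at most a fixed multiple of $\vol(B-Q^+)$. In the same way, if $\epsilon$ is less than the mean curvature of $F'$, then intersecting with an inner parallel copy of $Y$ shows that $Q^+$ misses a neighborhood of $F'$. So the frontier of $Q^+$ is an unconstrained minimizer. It is smooth \cite[Part III]{Ma}, and $H=-f_1>-f$. Since $f_1<f$, minimality for $J_1$ implies (B3). Finally $J(Q^+)\le J_1(Q^+)\le J_1(Q_0)\le J(Q_0)+\epsilon\vol Y$, which gives (B1) for small $\epsilon$.
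\end{proof}

\begin{lemma}\label{convexify}
Let $Q$ be $Y$ or a component of a barrier, and let $\epsilon>0$. There is a smooth function $u:Q\to[0,\epsilon]$ such that multiplying the metric by $e^{2u}$ makes $\partial Q$ strictly convex, and such that the old and new sectional curvatures satisfy
$$e^{2u}\kappa'\le\kappa+f^2/4<0.$$
\end{lemma}

\begin{proof}
Let $s\in[-\tau,0]$ be the outward distance parameter on a thin collar of $\partial Q$. For small $\tau$ its level sets have mean curvature $H>-f$, and second fundamental form bounded by a constant $L$ independent of $\tau$. Let $u$ vanish off the collar, and on the collar set
$$p=\frac{du}{ds}=(L+1)\exp\Bigl(\frac1\tau-\frac1{s+\tau}\Bigr).$$
Then $u\le(L+1)\tau$, and $p'\ge p/\tau^2\ge Lp+p^2$ for small $\tau$. The new boundary is strictly convex because $p(0)>L$. Consider a plane whose normal makes an angle $\theta$ with $\nabla s$. The formula for a conformal change gives
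$$e^{2u}\kappa'\le\kappa-pH-p^2-(p'-Lp-p^2)\sin^2\theta\le\kappa+pf-p^2\le\kappa+f^2/4.$$
The last quantity is negative, since $f\le1$ and $\kappa=-1$ wherever $f\ne0$.
\end{proof}

\begin{para}\label{states}
It follows that each component $Q$ of a barrier is irreducible and has no $\ZZ^2$ in its fundamental group. By (B1) and Lemma \ref{calibration}, $Y-Q$ does not lie in a collar of $F'$. Lemmas \ref{critical} and \ref{engaged} now give:
\begin{equation}\label{injective}
\text{if there is a lift to a barrier, then Case 1 holds and the lift is injective on $A$.}
\end{equation}

A \emph{state} is a pair $(Q,\psi')$ which either equals $(Y,\psi)$, or consists of a component $Q$ of a barrier and a lift $\psi'$ to $Q$. We attach to it a finite list of subgroups of $\pi_1(Q)$. If $\psi'$ is injective on $A$, the list consists of $\psi'_*(A)$ and the groups of the components of $F$ not contained in $K_A$. Otherwise $Q=Y$ and we are in Case 1, and the list consists of the trivial group and the groups of all components of $F$. Let $\wt Q$ be the disjoint union of the corresponding covers of $Q$. It contains a preferred copy of $F$.

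A \emph{wrapping} of the state is a compact three-dimensional submanifold $\wt U\subset\wt Q$ that meets $\partial\wt Q$ exactly in this copy of $F$ and satisfies
\begin{equation}\label{area}
\int_V\bigl(1-f^2/4\bigr)\,d\mu\le a+4\pi(k-1-\Delta)+1.
\end{equation}
Here $\mu$ is the push-forward to $Y$ of the area measure on $\Fr\wt U$. We write $U$ for the image of $\wt U$ in $Y$. The perimeter measure of $U$ is at most $\mu$.
\end{para}

\begin{lemma}\label{wrap}
Every state $(Q,\psi')$ has a wrapping such that there is a lift $\psi''$ with image in $\inter U$. If $\psi'$ is injective on $A$, and $\psi'(w)$ is freely homotopic in $Q$ to a loop of length less than $\ell$, then we can arrange that $\psi''(w)$ is freely homotopic in $\inter U$ to a loop of length less than $\ell$.
\end{lemma}

\begin{proof}
Suppose first that $\psi'$ is injective on $A$; then $\partial Q\neq\emptyset$. Give $Q$ the metric of Lemma \ref{convexify}, with $\epsilon$ small. Consider the closed geodesics of $Q$ representing $w$, the elements $e\in\mathcal E$, and the loops $c_e$. After a $C^\infty$-small change of metric, their images form a link. (Separate the strands at each crossing, keeping them geodesic there, and make the curves geodesic again by a conformal change supported away from the crossings.) Each of these elements and loops determines a closed geodesic in $\wt Q$. Let $\Lambda\subset\wt Q$ be the link that they form.

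By Thurston's theorems, $\pi_1(Q)$ is a convex cocompact Kleinian group of infinite covolume, and its finitely generated subgroups are quasiconvex \cite[Proposition 7.1]{Mo}. So each component of $\wt Q$ has a compact convex core \cite{Bo}, which has a smooth, strictly convex neighborhood \cite{PP}. Add to these neighborhoods the products joining them to the preferred copy of $F$, and call the result $N$. In view of their fundamental groups, the components of $N$ are compression bodies, with inner boundary $F$. Their outer boundary $S$ satisfies
$$2\pi\chibar(S)=2\pi(\chibar(F)+2k-2)=a+4\pi(k-1-\Delta).$$
Moreover $S$ is incompressible in $N-\Lambda$. A compressing disk would give a non-trivial free splitting of $A$ in which $w$ and the $P_i$ fix vertices, so $w$ would lie in a proper free factor.

We now change the metric inside a tubular neighborhood $\mathcal T$ of $\Lambda$, so thin that $\partial\mathcal T$ has very small area. In Fermi coordinates the metric agrees to first order along $\Lambda$ with the hyperbolic metric $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,ds^2$. The linear interpolation between the two is negatively curved near $\Lambda$. The flexibility lemma \cite[Theorem 1.2]{BH} says that a deformation near $\Lambda$ through solutions of an open second-order relation, which fixes $1$-jets along $\Lambda$, agrees near $\Lambda$ with such a deformation supported in a prescribed neighborhood. So we may assume that the metric is hyperbolic near $\Lambda$ and still negatively curved. There we replace $\sinh r$ by a smooth convex function which is a positive constant near $r=0$. This turns $N-\Lambda$ into a compact manifold of non-positive curvature with convex boundary.

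By \cite[Theorem 5.1 and \S7]{FHS}, each component of $S$ is homotopic in this manifold to an embedded least area surface, and by Waldhausen's theorem it is isotopic to that surface. These surfaces form a surface $S'$, which together with $F$ bounds an isotopic copy $N'\supset\Lambda$ of $N$. Set $\wt U=N'\cup\mathcal T$. The Gauss curvature of a minimal surface is at most the ambient sectional curvature, which is non-positive everywhere. So Lemma \ref{convexify} and the Gauss--Bonnet theorem bound the integral of $1-f^2/4$ over the part of $S'-\mathcal T$ above $V$ by $2\pi\chibar(S)$, up to an arbitrarily small error. This proves \eqref{area}.

Lift $\psi'|(K_A\cup F)$ to $\wt Q$, homotope it rel $F$ into the interior of $N'$, and project it to $U$. In $N'$ the loops $e$ and $c_e$ are freely homotopic to their geodesics, and these have the same projection to $Q$. So the map extends over each annulus of $K$, with image in $\inter U$. Two such extensions into $Q$ differ by an element of the centralizer of $\psi'_*(e)$. This centralizer is generated by the underlying primitive geodesic, which lies in $\inter U$. Hence we can choose the extension $\psi''$ homotopic to $\psi'$ rel $F$. The geodesic representing $w$ has length less than $\ell$ in the metric of $Y$, provided that $\epsilon$ and the perturbation were small.

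Now suppose that $\psi'$ is not injective on $A$, so that $w\notin\mathcal E$. Carry out the same construction using only the components of $F$ and the loops $c_e$. Map the circles of the cyclic $P_i$ to their closed geodesics, which lie in $\inter U$, and map the annuli as before. What remains of $K$ is a finite union of arcs. Lift the parts of them that are not yet covered to the universal cover of $Q$, and add very thin neighborhoods of these lifts to $\wt U$.
\end{proof}

We say that a wrapping is \emph{saturated} if $J(Q')\ge a-2$ for every region $Q'\supset U$.

\begin{proposition}\label{saturated}
Some state has a saturated wrapping.
\end{proposition}

\begin{proof}
Suppose not. Choose $r>0$ so that balls of radius $2r$ in $Y$ are convex and contractible, and have perimeter plus volume less than $1$. Consider any wrapping. There is a region $Q'\supset U$ with $J(Q')<a-2$, and adding such a ball $B$ leaves $J<a-1$. By Lemma \ref{barrier}, every compact subset of $(\inter U\cup\inter B)-F'$ therefore lies in a barrier.

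Applying this to the wrapping of $(Y,\psi)$ given by Lemma \ref{wrap}, we obtain a lift to a barrier. By \eqref{injective} we are in Case 1, so $\psi_*(w)$ has trivial image in $\pi_1(X)$. There are two possibilities for $\psi$, and we deal with them in \ref{choice} below by choosing $w$ so that $\psi_*(w)=1$ in $\pi_1(Y)$. Assume this for the moment.

The lift to a barrier represents $w$ by a loop of length less than some $\ell_0$. Since $Y$ has no null-homotopic closed geodesic, the Arzel\`a--Ascoli theorem gives a $\lambda>0$ with the following property. Every null-homotopic loop in $Y$ with length in $[r,\ell_0]$ has a subarc of length $r$ whose ends are less than $r-\lambda$ apart.

Suppose that a lift to a barrier represents $w$ by a loop of length less than $\ell\le\ell_0$. Apply Lemma \ref{wrap} to obtain $\psi''$ and a loop in $\inter U$ of length less than $\ell$. Inside a single ball $B$, this loop can be either contracted or shortened by $\lambda$. The image of $\psi''$ and the homotopies, pushed off $F'$, lie in a new barrier. After at most $\ell_0/\lambda+1$ repetitions we obtain a lift to a barrier that kills $w$. This contradicts \eqref{injective}.
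\end{proof}

\begin{para}\label{choice}
It remains to justify the choice of $w$ in Case 1. The complex $K$ does not depend on $w$ in that case, and any non-trivial element of $\ker\rho$ serves equally well in Lemma \ref{wrap}. If $\psi$ is not injective on $A$, we may therefore take $w$ in its kernel.

To exclude the other possibility, we restrict the class of lifts. In Case 1, throughout \ref{minimal} and Lemmas \ref{critical} and \ref{few annuli}, read ``engaged'' as ``not injective on $A$.'' Such lifts are engaged by Lemma \ref{engaged}, and $\phi$ itself is one. The constructions in \ref{lifts} and Lemma \ref{compress} never make the kernel of a lift smaller, so they preserve this class. The arguments therefore apply word for word, and give a critical pair $(Y,\psi)$ with $\psi$ not injective on $A$. Lemma \ref{critical} then says that every lift to an atoroidal domain is injective on $A$, unless the complement of the domain lies in a collar of $F'$. This is the only form in which the lemma is used. We adopt this choice of $(Y,\psi)$ and $w$ in Case 1.
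\end{para}

\section{Counting handles}\label{counting}

Fix a state $(Q,\psi')$ with a saturated wrapping. Let $O$ be the complement in $Y$ of the barrier of which $Q$ is a component, and let $O=\emptyset$ if $Q=Y$. Then $O\cap U=\emptyset$. By (B2), the mean curvature of $\Fr O$, regarded as the boundary of $O$, satisfies $H_O<f$. Define a measure on $Y$ by
$$\nu=f^2\mu+f\cdot\vol|_{Y-U}.$$

\begin{lemma}\label{small}
We have $\Delta\le k-1$ and $\nu(Y)\le64\pi(k-\Delta)$.
\end{lemma}

\begin{proof}
Set $e=\mu(V)-a+3$, and let $\sigma(s)$ be the area of $\{f=s\}-U$. Apply saturation to the regions $U\cup W$ and $U\cup W\cup\{f\ge s\}$. By \eqref{errors} we obtain, for almost every $s\in(0,1)$,
$$\int_{Y-U}f\le e,\qquad \mu\{f\ge s\}\le e+\sigma(s).$$
In particular $e\ge0$. By the coarea formula,
$$\int f^2\,d\mu=\int_0^12s\,\mu\{f\ge s\}\,ds\le e+2\int_{Y-U}f\le3e.$$
Now \eqref{area} gives $e\le4\pi(k-1-\Delta)+4+3e/4$. Thus $0\le e\le16\pi(k-1-\Delta)+16$. The lemma follows, since $\Delta$ is an integer and $\nu(Y)\le4e$.
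\end{proof}

\begin{para}\label{clean}
Set $t=\epsilon_0/1000$, and let $\eta>0$ be a small universal constant. We also assume that $\delta$ was chosen below a small universal constant. Enlarge $Y$, $Q$, $U$ and $\wt U$ across $F$ by a collar of width $1$, taken from the convex cocompact ends. The measure $\nu$ vanishes there.

Choose a maximal $t$-separated subset of $V_0-\Theta$. Call one of its points $p$ \emph{dirty} if $\nu(B(p,100t))\ge\eta$, and call $B(p,2t)$ a \emph{dirty ball}. The balls $B(p,100t)$ have bounded overlap, so by Lemma \ref{small} there are at most $C(k-\Delta)$ dirty points.

By symmetry of the double, each component $T$ of $\Theta$ is one of the following: a \emph{tube} far from $\Sigma$; a half-tube about a closed geodesic of $\Sigma$; a cusp; or a \emph{cylinder} about a short geodesic arc perpendicular to $\Sigma$ at both ends. Call a tube or cylinder \emph{clean} if no dirty point lies within distance $1$ of it. At most $C(k-\Delta)$ of them are not clean. Let $T^+$ and $T^{++}$ be obtained by increasing the radius of $T$ by $t$ and by $2t$. For a cylinder we extend these through the $\delta$-collars, so that they meet $F'$ in a \emph{top} disk and a \emph{bottom} disk. The \emph{middle disk} of a cylinder is the cross-section of $T^+$ by the plane bisecting its axis. A clean cylinder is \emph{pierced} if $O\cap T^{++}$ contains an arc from top to bottom.
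\end{para}

\begin{lemma}\label{obstacle}
\begin{enumerate}
\item Let $x\in\overline O$ lie in the $\delta$-neighborhood of $V_0$. Suppose that $\dist(x,\Theta)\ge3t/4$ and $\nu(B(x,t/2))<\eta$. Then $x$ is joined to $F'$ by a path in $\overline O\cap B(x,t/2)$.
\item If $T$ is a clean tube, then $T^+$ misses $\overline O$.
\item If $T$ is a clean cylinder which is not pierced, then its middle disk misses $\overline O$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that the component $O_1$ of $O\cap B(x,t/2)$ at $x$ misses $F'$, and set $m(r)=\vol(O_1\cap B(x,r))$. By (B3), for almost every $r<t/2$ the perimeter of $O_1\cap B(x,r)$ is at most $2m'(r)+m(r)$. The isoperimetric inequality gives $m'\ge m^{2/3}/C$, and so $\vol O_1\ge t^3/C$. On the other hand, fix $s<t/4$. The part of the ball where $f<s$ has volume at most $Ct^2(s+\delta)$, and the part of $O_1$ where $f\ge s$ has volume at most $\eta/s$. This is a contradiction if $s$ and $\delta$, and then $\eta$, are small enough.

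(2) By (1), $\overline O$ misses $\partial T^+$. At a point of $\overline O\cap T^+$ farthest from the core we would have $H_O\ge2>f$.

(3) Let $O_1$ be a component of $\overline O\cap T^+$. Since $T$ is not pierced, (1) shows that all points of $O_1\cap\partial T^+$ lie within $t/2$ of the same end, say the top. Let $\Pi$ be the plane perpendicular to the axis halfway between its midpoint and its upper end. Outside $T$ the displacement of the doubled axis is at least $\epsilon_0$. So in the shell between $T$ and $T^+$, the plane $\Pi$ is more than $10t$ from the top and from the middle disk. In particular $O_1\cap\partial T^+$ lies above $\Pi$.

No point of $O_1$ lies more than $t$ below $\Pi$. At the farthest such point, comparison with an equidistant surface would give $H_O\ge2\tanh t>t\ge f$. Hence in the closed shell $O_1$ lies above the middle disk. If $O_1$ met the middle disk, the lowest plane perpendicular to the axis that meets $O_1$ would touch $\Fr O$ at a point outside the shell. There $H_O\ge0=f$, again a contradiction.
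\end{proof}

\begin{para}\label{ambient}
We next define a manifold $Q^*\subset Y$ and a map $\theta:Q\to Q^*$. If no clean cylinder is pierced, let $Q^*=Q$ and let $\theta$ be the identity.

Otherwise choose one pierced cylinder $T_0$, cease to regard it as clean, and set $Q^*=\overline{Y-T_0^{++}}$. The complement in $T_0^{++}$ of a piercing arc retracts onto the side of $T_0^{++}$, because the angular coordinate on the side extends by linking number. This gives a map $\theta:Q\to Q^*$ which is the identity outside $T_0^{++}$ and is homotopic in $Y$ to the inclusion.

In this case $Q^*$ is the exterior of a geodesic arc, so it is irreducible. Its preimage in the universal cover of $Y$ has free fundamental group, because the distance from a generic point is strictly convex on each lift of the arc. An incompressible torus in $Q^*$ would compress in $Y$. It could not bound a solid torus, which would miss the arc. So it would lie in a ball of $Y$ and lift to that preimage, which is impossible. By the torus theorem, $Q^*$ (pushed off $F'$) is atoroidal. The arc joins different lifts of $F'$, as we saw in proving Lemma \ref{calibration}, so it lies in no collar of $F'$. By Lemma \ref{critical}, $\theta\psi'$ is injective on $A$.

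In all cases, then, $Q^*$ is irreducible and $\theta_*$ is injective on each group in the list of \ref{states}. We call a subgroup of $\pi_1(Q^*)$ \emph{listed} if it has a finite-index subgroup that is conjugate into the image of one of these groups.

Let $P_0$ be obtained from $\{f\ge t\}$ by removing the interiors of the dirty balls, and of $T_0^{++}$ if it is defined. We perturb the radii slightly so that everything is in general position. Form $P$ from $P_0$ by adding $T^+$ for each clean tube, and a thin $2$-handle along the middle disk of each clean cylinder. Then $P$ contains a collar of $F$ and misses $F'$. Set $R=\overline{Y-P}$.
\end{para}

\begin{lemma}\label{listed}
We have $P\subset Q^*$, and the fundamental group of each component of $P$ has listed image in $\pi_1(Q^*)$.
\end{lemma}

\begin{proof}
Let $x\in P_0$ and $B=B(x,t/4)$. Then $\mu(B)\le4\eta/t^2$ and $\vol(B-U)\le2\eta/t$. By Lemma \ref{obstacle}(1), $B$ misses $\overline O$. It meets $U$, so it lies in $Q$. With the rest of Lemma \ref{obstacle} this gives $P\subset Q^*$.

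For each lift $\wt B\subset\wt Q$ of $B$, the relative isoperimetric inequality gives
$$\min\bigl(\vol(\wt B\cap\wt U),\vol(\wt B-\wt U)\bigr)\le Ct\,\area(\wt B\cap\Fr\wt U).$$
The right-hand sides add up to at most $C\eta/t$. Call $\wt B$ \emph{heavy} if $\wt U$ fills more than half of it. For small $\eta$ no lift is exactly half filled. Some lift is heavy, since otherwise $\vol(B\cap U)\le C\eta/t$. The centers of the heavy lifts, as $x$ varies, therefore form an open and closed subset of the preimage of $P_0$ which maps onto $P_0$. This subset is compact because $\wt U$ is. So each component of $P_0$ has a finite cover in $\wt Q$, and its group has listed image. The solid tori and $2$-handles do not join components or enlarge these images.
\end{proof}

\begin{lemma}\label{remainder}
We have $h(R,F')\le C(2k-\Delta)$.
\end{lemma}

\begin{proof}
Write $R$ as the union of the dirty balls and the set $R_0$ that would have been obtained without removing them from $P$. The half-tubes and the cusps contribute only collars to $R_0$. So $R_0$ is a regular neighborhood of the union of $F'$, the bindings, the pages, and the axes of the tubes and cylinders that are not clean. Build it on $F'$. A binding with $v$ annuli needs at most $v+1$ handles of index $1$, and a page or an axis needs at most one. By Lemma \ref{few annuli} and \ref{clean}, $h(R_0,F')\le Ck+C(k-\Delta)$.

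Now add the dirty balls one at a time. In the ball of radius $3t$ about a dirty point, $R_0$ and the dirty balls are defined in the hyperboloid model by boundedly many polynomial inequalities of bounded degree. Such configurations have only finitely many topological types \cite[\S9.3]{BCR}. So each ball contributes a bounded number of handles, and there are at most $C(k-\Delta)$ balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first relation}]
We must prove \eqref{goal}. The first inequality is part of Lemma \ref{small}. If $Y$ is an $I$-bundle and $F\ne\emptyset$ then $h(Y,F)\le1$, so we exclude this case.

Compress $\Fr P$ in $Q^*$ as long as possible. A disk in $P$ cuts $P$ and adds a $2$-handle to $R$. A disk in $R$ cuts $R$ and adds a $2$-handle to $P$. Each sphere that remains bounds a ball in $Q^*$ containing only other spheres of $\Fr P$. Remove the spheres, innermost first, by transferring these balls from one side to the other. By \ref{handles}, none of these moves increases $h(R,F')$. None of them enlarges the image of the group of a component of $P$, so the conclusion of Lemma \ref{listed} persists.

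At the end $\Fr P$ is incompressible in $Q^*$, and the group of each of its components is a listed surface group. Every group in our list is a free product of a free group and of groups of components of $F$. So each of these surface groups has a finite-index subgroup conjugate into the group of a component of $F$. Hence each component of $\Fr P$ is incompressible in $Y$ and parallel to a component of $F$.

Thus $\Fr P$ cuts $Y$ into collars and one piece $Y_0$ isotopic to $Y$. If $Y_0$ lay in $P$, then the one-ended group $\pi_1(Y)$ would have a finite-index subgroup inside the group of a component of $F$, and $Y$ would be an $I$-bundle. So $Y_0$ is a component of $R$, and $h(Y,F')\le C(2k-\Delta)$ by Lemma \ref{remainder}. Since $\Delta+1\le k\le 2k-\Delta$, the second inequality of \eqref{goal} follows from \eqref{flip}.
\end{proof}

\section{The proofs of the main theorems}\label{main section}

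\begin{proof}[Proof of Theorem A]
We use the notation of Section \ref{annuli}. Fix integers $b\ge\max(38,37C_0)$ and $c>4b+1400$. For an admissible $Z$, let $q(Z)$ be the least size of a family of subgroups of $\Gamma$, each cyclic or carried by a component of $Z$, that generates a group containing $A_0$. Then $q(\emptyset)\le r$, and $q$ does not increase when $Z$ is enlarged. Among the admissible $Z$ with $\chibar(Z)+q(Z)\le r$, choose one that minimizes
$$\Psi(Z)+c\,q(Z).$$
Then $Z$ is reduced and $\chibar(Z)\le r-1$. Comparison with the empty set gives $h(Z)\le cr$. It suffices to show that a component of $Z$ carries $A_0$.

Choose a family realizing $q(Z)$. Its members are non-trivial. We may assume that each of them is cyclic or is \emph{full}, meaning that it equals $\Gamma_z$ for a chosen $Z$-vertex $z$. We may also assume that no two full members come from the same component of $Z$, since one of two such members can be replaced by the cyclic group on a conjugating element. Declare a member to be peripheral if it meets the stabilizer of some $Z$-vertex non-trivially. Subject to these conditions, choose the family with as many peripheral members as possible. Let $A$ be the abstract free product of the members, and let $\rho:A\to\Gamma$ be the natural map.

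If $\rho$ is injective, then by Kurosh's theorem $A_0$ is conjugate into a full member, and we are done. Suppose that $\rho$ is not injective. We shall contradict the choice of $Z$.

\smallskip
\emph{Step 1: locating a relation.}
Each peripheral member fixes a vertex of $T_Z$; for a full member we use its chosen vertex. Apply Lemma \ref{fold} to obtain $R$ and $v$, and let $x$ be the image of $v$ in $T_Z$. (If $Z=\emptyset$, take $R$ to be a point.) Consider the non-peripheral elements of $A_v$ whose image in $\Gamma$ is trivial or fixes an edge at $x$. Let
$$A'=E_1*\dots*E_s*\Phi'$$
be a free factor of $A_v$ containing such an element, of the least possible Kurosh rank $k$. Let $P^{(i)}$ and $A^+$ be as in Lemma \ref{factor}.

We have $k\ge2$. Otherwise $A'=A^+$ is a non-peripheral cyclic free factor of $A$, and we could use its image as a member of a new family of the same size. That image is trivial or meets the stabilizer of a $Z$-vertex non-trivially. The first case contradicts the definition of $q(Z)$, and the second contradicts the choice of the family.

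\smallskip
\emph{Step 2: carrying $\rho(A')$.}
We find an admissible $Z_1\supset Z$, with a component that carries $\rho(A')$, such that
$$\chibar(Z_1)\le\chibar(Z)+k-1,\qquad \Psi(Z_1)\le\Psi(Z)+2bk.$$
If $x$ is a $Z$-vertex, take $Z_1=Z$. Otherwise let $X_0$ be the component of $X$ covered by $x$, and set $\partial_0X_0=X_0\cap\partial Z$. We check the hypotheses of Theorem \ref{first relation} for $A'\to\Gamma_x=\pi_1(X_0)$. Hypothesis (2) holds by the choice of $A'$.

By Lemma \ref{fold}(2), $E_i$ is the whole stabilizer of $x$ in $P^{(i)}$. If $P^{(i)}$ is cyclic, then a non-trivial element of $E_i$ fixes a $Z$-vertex, and hence an edge at $x$. Suppose that $P^{(i)}$ is full, with vertex $z$. If $z$ is not adjacent to $x$, then $E_i$ fixes an edge at $x$, and is cyclic by Lemma \ref{reduced}(1). If $z$ is adjacent to $x$, then $E_i$ maps isomorphically onto the stabilizer of the edge between them.

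Suppose finally that two indices $i,j$ of this last kind give edges over the same component of $\partial Z$. Then $P^{(i)}$ and $P^{(j)}$ come from the same member of the family. So they are conjugate by some $g\in A$, which we can adjust by an element of $P^{(i)}$ so that it carries the first edge to the second. Then $gv$ and $v$ both lie in $R_{P^{(j)}}$ and both map to $x$. Hence $g\in A_v$, and $i=j$. This verifies hypothesis (1).

Let $Y^*$ be given by Theorem \ref{first relation}, and set $\Delta=\Delta(Y^*,F)$ and $Z_1=Z\cup Y^*$. Then $\chibar(Z_1)=\chibar(Z)+\Delta$, and \eqref{growth} gives
$$\Psi(Z_1)-\Psi(Z)\le37C_0(2k-\Delta)+b\Delta\le2bk.$$

\smallskip
\emph{Step 3: carrying $\rho(A^+)$.}
Let $z$ be a $Z_1$-vertex fixed by $\rho(A')$. We apply Lemma \ref{join} once for each index $i\le s$, and each time we replace $z$ by the new vertex containing it. First treat the groups $P^{(i)}$ chosen in Lemma \ref{factor}. If $P^{(i)}$ is full, join $z$ to the vertex that contains the chosen vertex of $P^{(i)}$. If $P^{(i)}=\langle g\rangle$ is cyclic, join $z$ to $\rho(g)z$. Then, for each conjugating element $g$ of Lemma \ref{factor}, join $z$ to $\rho(g)z$. In every case the two stabilizers contain the relevant group $\rho(E_i)\ne1$, so the lemma applies.

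We obtain an admissible $Z_2\succeq Z_1$, with a component that carries $\rho(A^+)$, such that $\Psi(Z_2)\le\Psi(Z)+(2b+700)k$. Since $A^+$ is a free factor of Kurosh rank $k$, we have $q(Z_2)\le q(Z)-(k-1)$. Thus $\chibar(Z_2)+q(Z_2)\le r$. Since $k-1\ge k/2$, we also have
$$\Psi(Z_2)+c\,q(Z_2)<\Psi(Z)+c\,q(Z).$$
This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose first that $M$ is closed. A finite-index subgroup is freely indecomposable and has cohomological dimension $3$. So the submanifold given by Theorem A is $M$ itself, and $g(M)\le Cr$.

If $M$ has cusps, then the subgroup maps onto a finite-index subgroup in every Dehn filling. Hence every closed hyperbolic filling has genus at most $Cr$. By \cite[Theorem 1.1]{FP}, if the filling slopes and their shortest longitudes are long enough in terms of $Cr$, then every Heegaard surface of genus at most $Cr$ in the filling is isotopic to a Heegaard surface of $M$. So $g(M)\le Cr$.
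\end{proof}

\begin{proof}[Proof of Theorem C]
The first inequality is classical. For the second, the reduction to the hyperbolic case follows Weidmann \cite{W2}. By Grushko's theorem and geometrization, we may assume that $M$ is irreducible and that $r=\rank\pi_1(M)\ge1$.

We first note that $h(N)\le C\rank\pi_1(N)$ when $N$ is a Seifert fibered space other than $S^3$, a closed Sol manifold, or a compact manifold whose interior is hyperbolic of finite volume. Sol manifolds have bounded genus. For a Seifert fibered space, $h$ is at most linear in the genus and the numbers of cone points and boundary components of the base, and these are at most linear in the rank of the orbifold group. In the hyperbolic case, $N$ has at most $\rank\pi_1(N)$ boundary tori, and $h(N)$ exceeds the Heegaard genus by at most twice their number. So Theorem B applies.

If $M$ is not one of these manifolds, cut it along its $n\geq1$ canonical tori into pieces $N_v$. The resulting splitting of $\pi_1(M)$ is $4$-acylindrical; see \cite[Lemma 2.4]{WZ} and its proof. We use two theorems of Weidmann on minimal $4$-acylindrical splittings with non-trivial edge groups. By \cite{W1} the number of vertices is at most $Cr$, so $n\le Cr$. By \cite{W2}, the sum of the ranks of the vertex groups exceeds twice the sum of the ranks of the edge groups by at most $Cr$. Hence $\sum_v\rank\pi_1(N_v)\le Cr$. Regluing along a torus needs only one $1$-handle, so
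$$g(M)\le\sum_vh(N_v)+n\le Cr.\qedhere$$
\end{proof}

\end{document}
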